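\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PA}{\mathcal{PA}}
\newcommand{\Sig}{\mathrm{Sig}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{A}}
\newcommand{\fb}{\mathfrak{B}}
\newcommand{\fc}{\mathfrak{C}}

\title{\bf Matching Preferential Attachment Graphs without Seeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graph matching asks for the hidden correspondence between the vertices of two noisy copies of a network. Korula and Lattanzi studied it for two copies of a preferential attachment graph, each keeping every edge with probability $s$. Their algorithm needs a positive fraction of the correspondence as a seed. We show that no seeds are needed, and we find the threshold for the problem. Let $p_c$ be the percolation threshold of the model. If $s^2>p_c$, an algorithm running in time $n^{1+o(1)}$ matches linearly many vertices with no errors. If $s^2\le p_c$, no estimator matches more than $o(n)$ vertices. In the Barab\'asi--Albert case $p_c=0$, so every fixed $s>0$ suffices. When each vertex may be given a slowly growing list of candidates, we also determine the optimal fraction of successes and attain it in the same running time. The proof builds on an argument of \L{}uczak, Magner and Szpankowski for the asymmetry of these graphs.
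\end{abstract}

\section{Introduction}

The problem of aligning two similar graphs arises in areas ranging from the de-anonymization of social networks \cite{ns} to the comparison of protein interaction networks \cite{sxb}. Its usual probabilistic form is due to Pedarsani and Grossglauser \cite{pg}. Two graphs are obtained from a common parent by keeping each edge independently with probability $s$. The vertices of one of them are shuffled, and the task is to undo the shuffle.

The networks behind these applications have heavy-tailed degrees. For this reason Korula and Lattanzi \cite{kl} took the parent to be a preferential attachment graph, in which each new vertex brings $m$ edges. They identified most vertices when $m$ is large enough and each vertex is, with a fixed positive probability, a \emph{seed} whose partner is revealed in advance. Later work reduced the number of seeds for a different power-law model, that of Chung and Lu: first to $n^{\epsilon}$ seeds of high degree \cite{cgl,bfk}, and then to polylogarithmically many random seeds \cite{yxl}. For preferential attachment with $s<1$, we know of no earlier efficient algorithm that works without seeds, and of no determination of the values of $s$ for which matching is possible at all.

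We settle both questions for affine preferential attachment with any $m\ge2$ and any power-law exponent. A positive fraction of the vertices can be matched if and only if the edges common to the two copies form a giant component. Whenever it can be done, it can be done in almost linear time, with no seeds and no errors.

Our starting point is the proof by \L{}uczak, Magner and Szpankowski \cite{lms} that preferential attachment graphs with $m\ge3$ are asymmetric. Their argument has two parts. The degrees of early vertices are so spread out that they identify those vertices. Every other vertex is then fixed by its links to vertices already fixed, since two vertices are unlikely to make the same choices. Noise obstructs both parts: it perturbs the degrees, and it may delete all the edges that a vertex chose. We therefore apply the first part \emph{inside a neighborhood}. The older neighbors of a moderately old vertex have degrees so spread out that, even after rounding off the noise, they identify that vertex. This yields $n^{1-o(1)}$ correctly matched \emph{anchors}. In the second part we replace edges by short disjoint paths to anchors. Our impossibility proof uses another observation from \cite{lms}, that the probability of a graph is unchanged by many rearrangements of its history.

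We now review related work on graph matching. For sparse Erd\H{o}s--R\'enyi parents, the information-theoretic threshold is known \cite{gml,dd}. The polynomial-time algorithms of \cite{mwxy,glm,cwy} need $s^2$ to exceed Otter's constant $0.338\ldots$, and there is evidence of hardness below it \cite{ddl,li}. Our results show that preferential attachment has no such computational gap. Vassaux \cite{vassaux} recently gave a general sufficient condition for partial recovery and obtained the percolation threshold for Chung--Lu parents. His estimator optimizes over all permutations. His converse assumes conditionally independent edges, and so does not cover a model with fixed out-degrees.

Several of our ingredients have precedents. Identifying vertices through degrees goes back to Babai, Erd\H{o}s and Selkow \cite{bes}, and degrees of neighbors were used for matching in \cite{dmwx}. B\"aumler, R\'acz, Ross and Sridhar \cite{brrs} compare early vertices of two correlated trees through the estimated ages of their neighbors. Disjoint paths to seeds appear in the work of Mossel and Xu \cite{mx}. Requiring several branches, so that an error forces short cycles, is an idea of \cite{glm,cwy}. Our sprinkling argument is of the kind used in \cite{abs}. Permuting small components to prove impossibility is due to Ganassali, Massouli\'e and Lelarge \cite{gml}.

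Section~\ref{sec-main} states the results and the algorithm. Section~\ref{sec-deg} contains the estimates on degrees, including the identification of the anchors. We analyze the algorithm in Section~\ref{sec-proof1} and prove the optimality result in Section~\ref{sec-proof2}. One concentration lemma is proved in the Appendix.

\section{Main Results}\label{sec-main}

Fix an integer $m\ge2$ and reals $\delta>-m$ and $s\in(0,1]$. Put
\[
\nu=2m+\delta,\qquad \theta=m/\nu,\qquad \chi=1-\theta .
\]
The multigraph $G\sim\PA(m,\delta;n)$ has vertex set $[n]$. Each vertex $t\ge2$ owns $m$ \emph{slots} $(t,1),\dots,(t,m)$. Each slot receives a \emph{target} $u<t$ and creates an edge $tu$. The slots of vertex $2$ have target $1$. The other slots are filled in lexicographic order, according to
\begin{equation}\label{eq-model}
P\big((t,j)\text{ has target }u\mid\text{earlier slots}\big)=\frac{\deg(u)+\delta}{c_{t,j}},
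\qquad c_{t,j}=\nu(t-1)-2m+j-1,
\end{equation}
where $\deg(u)$ is the current degree. This is the standard sequential model, called model (d) in \cite{hhr}. The case $\delta=0$ is the Barab\'asi--Albert rule, which \cite{kl} studies in the variant with loops.

Each edge of $G$ is placed in $G_1$ with probability $s$ and in $G_2$ with probability $s$, all independently. Let $H$ consist of the edges placed in both. We observe the undirected multigraphs $G_1$ and $\pi(G_2)$, where $\pi$ is a uniformly random permutation of $[n]$. A pair $(u,v)$ is \emph{true} if $v=\pi(u)$ and \emph{false} otherwise. Our algorithms ignore vertex labels. Our impossibility result holds even though the labels of $G_1$ reveal the order of arrival.

We write $G[t]$ and $H[t]$ for the subgraphs induced by $[t]$, and whp for ``with probability tending to $1$''. A bound with an error $o(n)$ holds whp if it holds whp with error $\epsilon n$, for each fixed $\epsilon>0$.

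The graph $H$ is bond percolation on $G$ with parameter $s^2$. We use the following known results about it.

\begin{fact}[\cite{bbcs,ghhr}; {\cite[Theorem 1.1]{hhr}}]\label{fact-local}
The graph $G$ converges locally in probability to a locally finite random rooted tree, the P\'olya point tree. Let $\T$ be the cluster of its root after bond percolation with parameter $s^2$. Then $P(|\T|=\infty)$ is the limiting density of the largest component of $H$. It is positive if and only if $s^2>p_c$, where $p_c=0$ for $\delta\le0$, and
\[
p_c=\frac{\delta}{2\big(m(m+\delta)+\sqrt{m(m-1)(m+\delta)(m+1+\delta)}\big)}\qquad\text{for }\delta>0 .
\]
\end{fact}

Let $\zeta_r$ be the probability that $\T$ contains $r$ infinite paths that start at the root and are otherwise disjoint. Thus $\zeta_1\ge\zeta_2\ge\zeta_3$, and $\zeta_1$ is the density of the giant component of $H$.

\begin{theorem}[Matching without seeds]\label{th-main}
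Let $s^2>p_c$. There is a deterministic algorithm, not depending on $m$, $\delta$ or $s$, which whp runs in time $n^{1+o(1)}$ and outputs two sets of pairs $M_3$ and $M_2$ with the following properties.
\begin{enumerate}
\item[(i)] $M_3$ contains no false pair and at least $(\zeta_3-o(1))n$ true pairs. Moreover $\zeta_3>0$.
\item[(ii)] $M_2$ contains at most $n^{o(1)}$ false pairs and at least $(\zeta_2-o(1))n$ true pairs. It contains $(u,\pi(u))$ for all but $o(n)$ vertices $u$ of the $2$-core of $H$.
\end{enumerate}
\end{theorem}

A \emph{$\lambda$-list estimator} is a function of the observation, possibly randomized, that assigns to each vertex $u$ a set $\Li(u)$ of at most $\lambda$ vertices. It \emph{succeeds} at $u$ if $\pi(u)\in\Li(u)$. An ordinary estimator of $\pi$ has $\lambda=1$.

\begin{theorem}[Optimal recoverable fraction]\label{th-opt}
Let $s\in(0,1]$ and $1\le\lambda=\lambda(n)=o(n)$.
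\begin{enumerate}
\item[(i)] Every $\lambda$-list estimator succeeds whp at no more than $(\zeta_1+o(1))n$ vertices.
\item[(ii)] If $\lambda\to\infty$, however slowly, there is a $\lambda$-list estimator that whp runs in time $n^{1+o(1)}$ and succeeds at $(\zeta_1-o(1))n$ vertices.
\end{enumerate}
\end{theorem}

\begin{corollary}[Threshold]
If $s^2\le p_c$, every estimator of $\pi$ is whp correct on only $o(n)$ vertices. If $s^2>p_c$, then whp $\Omega(n)$ vertices can be matched with no errors in time $n^{1+o(1)}$.
\end{corollary}

\begin{remark}
We always have $p_c<1/(2m)\le1/4$, which is below Otter's constant. Also $\zeta_3\to1$ as $ms^2\to\infty$. Indeed, the root of the P\'olya point tree has $m$ older children, as does each of these, and so on. Hence $\T$ contains a Galton--Watson tree with offspring law $\mathrm{Binomial}(m,s^2)$.
\end{remark}

We now describe the algorithm. Its parameters are
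\[
q=\big\lceil e^{(\log n)^{1/4}}\big\rceil,\qquad D=q^{3.1},\qquad
k=\Big\lceil\frac{5\log n}{\log q}\Big\rceil,\qquad L=\big\lfloor(\log n)^{1/2}\big\rfloor .
\]
Note that $q$ exceeds every fixed power of $\log n$, that $\log q=o(L)$, and that $q^{L}=n^{o(1)}$. Write $\deg_i$ for the degree in $G_i$, and call a vertex \emph{light} in $G_i$ if $\deg_i\le D$. An \emph{$r$-spider} is a union of $r$ paths of positive length, its \emph{legs}, which start at a common \emph{center} and are otherwise vertex-disjoint. The far ends of the legs are its \emph{feet}.

\medskip\noindent\textbf{Step 1.} For integers $q\le j<2q$ let $I_j=[jq^2,(j+1)q^2)$. The \emph{signature} of $u$ in $G_i$ is
\[
\Sig_i(u)=\{j:\ \deg_i(x)\in I_j\text{ for some neighbor $x$ of $u$ in }G_i\}.
\]
Call $(u,v)$ an \emph{anchor pair} if $u$ is light in $G_1$, $v$ is light in $G_2$, and the sets $\Sig_1(u)$ and $\Sig_2(v)$ each have at most $\log^6n$ elements and share at least $k$.

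\medskip\noindent\textbf{Step 2.} For $r\in\{2,3\}$, put $(u,v)$ in $M_r$ if there are $r$-spiders of light vertices, centered at $u$ in $G_1$ and at $v$ in $G_2$, with the following property. For each $i\le r$, the two $i$th legs have the same length, this length is at most $L$, and their feet form an anchor pair.

\section{Results on the Degree Sequence}\label{sec-deg}

Since the algorithm ignores labels, we take $\pi$ to be the identity in its analysis. The letters $C,c$ denote positive constants that do not depend on $n$ and may change from line to line. Set
\[
t_0=\big\lfloor n(q^3\log^3n)^{-1/\theta}\big\rfloor,\qquad t_-=\lfloor t_0/\log n\rfloor,\qquad n_0=\lfloor n/2\rfloor .
\]
Both $t_0$ and $t_-$ are $n^{1-o(1)}$ and $o(n)$. The vertices that we will show to be anchors are those of
\[
A=\{u:\ t_-<u\le t_0,\ \deg_{G[n_0]}(u)\ge q^3\log^2n\}.
\]
This set is determined by $G[n_0]$, which will matter in Section~\ref{sec-proof1}.

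In this section we work with the P\'olya urn description of $G$.

\begin{fact}[\cite{bbcs}; {\cite[Chapter 5]{hofstad}}]\label{fact-urn}
For $2\le t\le n$ let $\Gamma_t$ and $\Gamma'_t$ be independent Gamma variables with scale $1$ and shapes $m+\delta$ and $\nu t-3m-\delta$. Put $\psi_1=1$, $\psi_t=\Gamma_t/(\Gamma_t+\Gamma'_t)$ and $S_t=\prod_{t<i\le n}(1-\psi_i)$. Given these variables, let all slots choose their targets independently, a slot of $t$ choosing $u<t$ with probability $\psi_uS_u/S_{t-1}$. The resulting graph has law $\PA(m,\delta;n)$.
\end{fact}

We call the Gamma variables the \emph{environment}. Put $w_u=\nu n\psi_uS_u$ and $h_t=1/(nS_{t-1})$. Given the environment,
\begin{equation}\label{eq-slot}
P(\text{a given slot of $t$ has target $u$})=w_uh_t/\nu\qquad(u<t).
\end{equation}
Write $h(X)=\sum_{x\in X}h_x$, and define
\begin{align*}
X_j^+&=\{x\ge2:\ (j-1)q^2\le sw_x\le(j+2)q^2\},\\
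X_j^-&=\{x>t_0:\ (j+\tfrac13)q^2\le sw_x\le(j+\tfrac23)q^2\},\\
\W&=\{u:\ w_u\le2D/s\}.
\end{align*}
Part (c) of the next lemma is the form in which we use the spread of degrees.

\begin{lemma}[Typical environments]\label{lem-env}
Whp the environment has the following properties.
\begin{enumerate}
\item[(a)] $h_t\le n^{-\theta}t^{-\chi}\log n$ for all $t\ge2$, and $w_t\ge t\psi_t(n/t)^\theta/\log n$ for all $t\ge1$.
\item[(b)] For all $t>\sqrt n$ we have $\Gamma_t\le C\log n$ and
\[
h_t=(1+O(n^{-1/5}))\,n^{-\theta}t^{-\chi},\qquad w_t=(1+O(n^{-1/5}))\,\Gamma_t(n/t)^\theta .
\]
All but $o(t_0)$ vertices $t\le t_0$ have $\Gamma_t\ge4/\log n$.
\item[(c)] $h(X_j^+)\le Cq^{-4}$ and $h(X_j^-)\ge cq^{-4}$ for all $q\le j<2q$.
\item[(d)] $\sum_{t\in\W}(n/t)^{m\chi}\le nq^{C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variables $\log(1-\psi_i)$ are independent, with mean $-\chi/i+O(i^{-2})$ and variance $O(i^{-2})$. By Kolmogorov's maximal inequality, whp $|\log S_t-\chi\log(t/n)|$ is at most $\frac12\log\log n$ for all $t$, and is $O(n^{-1/5})$ for all $t\ge\sqrt n-1$. Chernoff bounds show that whp $\Gamma_t\le C\log n$ and $\Gamma_t'=(1+O(n^{-1/5}))\nu t$ for all $t>\sqrt n$. This gives (a) and (b), with the last assertion of (b) following from Markov's inequality.

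For (c), the vertices $x\le\sqrt n$ contribute $O(n^{-\theta/2}\log n)=o(q^{-4})$, by (a). For $x>\sqrt n$, part (b) lets us replace $h_x$ by $n^{-\theta}x^{-\chi}$ and $w_x$ by $\Gamma_x(n/x)^\theta$, provided that we widen the interval defining $X_j^+$, and narrow the one defining $X_j^-$, by $q^2/10$ at each end. The resulting sums have independent terms.

To compute their means, let $t_1=nq^{-3/\theta}>t_0$, so that $n^{-\theta}x^{-\chi}=q^{-3}(x/t_1)^\theta/x$. The vertex $x$ is counted when $\Gamma_x$ lies in an interval $[y,y(1+\Theta(1/q))]$ with $y=\Theta((x/t_1)^\theta)$. The density $f$ of $\Gamma_x$ satisfies $yf(y)\le C\min(1,y^{-2})$. Hence the mean of either sum is at most
\[
Cq^{-4}\sum_x\frac1x\min\big\{(x/t_1)^\theta,(x/t_1)^{-\theta}\big\}=O(q^{-4}).
\]
Since $f$ is bounded below on compact subsets of $(0,\infty)$, the vertices $t_1<x\le2t_1$ contribute at least $cq^{-4}$ to either mean. Every term is at most $n^{-\theta}$. By Chebyshev's inequality, each sum is therefore within a factor $2$ of its mean with probability $1-O(n^{-\theta}q^4)$. A union bound over $j$ proves (c).

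For (d), part (a) shows that $t\in\W$ implies $t\psi_t\le q^4(t/n)^\theta$. This fails for $t=1$. For $t\ge2$, the Beta density of $\psi_t$ is at most $Ct^{m+\delta}z^{m+\delta-1}$ for $z\le1/2$, so $P(t\psi_t\le y)\le Cy^{m+\delta}$ for every $y>0$. Since $\theta(m+\delta)=m\chi$, we get
\[
\E\sum_t(n/t)^{m\chi}\,\mathbf 1\{t\psi_t\le q^4(t/n)^\theta\}\le Cnq^{4(m+\delta)} .
\]
Markov's inequality completes the proof.
\end{proof}

For the rest of this section we condition on an environment with properties (a)--(d).

\begin{lemma}[Degrees and weights]\label{lem-deg}
Whp, for all $u\in[n]$ and $i\in\{1,2\}$,
\[
|\deg_i(u)-sw_u|\le C\big(\sqrt{w_u\log n}+\log n+n^{-c}w_u\big),\qquad \deg_G(u)\le2w_u+C\log n,
\]
and $\deg_{G[n_0]}(u)\ge w_u/3-C\log n$ for all $u\le t_0$. On this event:
\begin{enumerate}
\item[(i)] every vertex that is light in $G_1$ or $G_2$ lies in $\W$ and has degree $O(D)$ in $G$;
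\item[(ii)] $\deg_i(x)\in I_j$ implies $x\in X_j^+$, and $x\in X_j^-$ implies $\deg_1(x),\deg_2(x)\in I_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq-slot}), the number of slots with target $u$ is a sum of independent indicators with mean $\theta w_u\sum_{t>u}h_t$. By Lemma~\ref{lem-env}(a,b), the quantity $\theta\sum_{t>u}h_t$ equals $1+O(n^{-c})$ if $u\le\sqrt n$. Otherwise it equals $1-(u/n)^\theta+O(n^{-c})$, and then $w_u(u/n)^\theta=O(\log n)$. So the mean is $(1+O(n^{-c}))w_u+O(\log n)$. If $u\le t_0$ and we count only slots of vertices $t\le n_0$, the mean is $(2^{-\theta}+o(1))w_u\ge w_u/2$.

A vertex owns at most $m$ slots. The three inequalities now follow from Bernstein's inequality and a union bound. They imply (i) directly. They imply (ii) because the error is $o(q^2)$ when $w_x=O(q^3)$.
\end{proof}

The next result is the key lemma. It shows that signatures never confuse two light vertices, and that they identify every vertex of $A$.

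\begin{lemma}[Anchors]\label{lem-anchor}
Whp every anchor pair is true, and $(u,u)$ is an anchor pair for every $u\in A$. Moreover $|A|=(1-o(1))t_0$, and every vertex $u>t_-$ has degree at most $D$ in $G$.
\end{lemma}

\begin{proof}
Suppose that the event of Lemma~\ref{lem-deg} holds and that $(u,v)$ is an anchor pair with $u\ne v$. Then $u,v\in\W$. For each $j\in\Sig_1(u)\cap\Sig_2(v)$, there are a neighbor $x_j$ of $u$ with $\deg_1(x_j)\in I_j$ and a neighbor $y_j$ of $v$ with $\deg_2(y_j)\in I_j$. Both lie in $X_j^+$. The $x_j$ are distinct from one another, and so are the $y_j$.

Discard the at most $2m$ indices for which $x_j<u$ or $y_j<v$. For each of $k-2m$ remaining indices $j$, some slot owned by a vertex of $X_j^+$ has target $u$, and some such slot has target $v$. All these slots are distinct, because $u\neq v$.

For fixed $u\in\W$ and $j$, the probabilities (\ref{eq-slot}) sum over the slots of $X_j^+$ to at most $\theta w_uh(X_j^+)\le Cq^{-0.9}$. Distinct slots are independent. So for fixed $u\ne v$ in $\W$, such a system of slots exists with probability at most
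\[
\binom{q}{k-2m}\big(Cq^{-0.9}\big)^{2(k-2m)}\le\big(C^2q^{-0.8}\big)^{k-2m}\le n^{-4+o(1)} .
\]
A union bound over $u$ and $v$ proves the first assertion.

By Lemma~\ref{lem-env}(b), every $u>t_-$ has $w_u\le Cq^3\log^5n$, and hence $\deg_G(u)\le D$. Every $u\in(t_-,t_0]$ with $\Gamma_u\ge4/\log n$ has $w_u\ge(4-o(1))q^3\log^2n$, and hence lies in $A$. This gives $|A|=(1-o(1))t_0$. In the other direction, every $u\in A$ has $w_u\ge\frac13q^3\log^2n$.

Now fix any $u\in(t_-,t_0]$ with $w_u\ge\frac13q^3\log^2n$. Let $E_j$ be the event that the first slot of some vertex of $X_j^-$ creates an edge of $H$ with target $u$. The sets $X_j^-$ are disjoint, so these events are independent, and
\[
P(E_j)\ge1-\exp\big(-s^2w_uh(X_j^-)/\nu\big)\ge cq^{-1}\log^2n .
\]
With probability $1-n^{-\omega(1)}$, at least $c\log^2n\ge k$ of them occur. By Lemma~\ref{lem-deg}(ii), each one that occurs gives an element of $\Sig_1(u)\cap\Sig_2(u)$.

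Finally, $|\Sig_i(u)|$ is at most $m$ plus the number of slots with target $u$ owned by vertices of $\bigcup_jX_j^+$. This number has mean $O(w_uq^{-3})=O(\log^5n)$. So $|\Sig_i(u)|\le\log^6n$ with probability $1-n^{-\omega(1)}$. A union bound over $u$ finishes the proof.
\end{proof}

Let $G^*$ be the simple graph underlying the subgraph of $G$ induced by the vertices that are light in $G_1$ or in $G_2$.

\begin{lemma}[Light vertices span few short cycles]\label{lem-sparse}
Whp $G^*$ has maximum degree $O(D)$ and at most $n^{o(1)}$ cycles of length at most $4L$. Moreover, no connected subgraph of $G^*$ on at most $6L+2$ vertices has more edges than vertices.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-deg}(i), the degree bound holds and it suffices to count subgraphs with all vertices in $\W$. For $u<t$ with $u\in\W$, the probabilities (\ref{eq-slot}) sum over the slots of $t$ to at most $q^4(n/t)^\chi/n$. Distinct edges use distinct slots, and each vertex is the younger end of at most $m$ edges. Hence a fixed simple graph with $e$ edges on a vertex set $U\subseteq\W$ is present with probability at most
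\[
(q^4/n)^{e}\prod_{t\in U}(n/t)^{m\chi}.
\]
By Lemma~\ref{lem-env}(d), the expected number of copies of a graph with $\ell\le6L+2$ vertices and $e\le\ell+1$ edges is at most $(q^4/n)^e(nq^C)^\ell=n^{\ell-e+o(1)}$. There are $L^{O(L)}=n^{o(1)}$ such graphs. A connected graph with more edges than vertices has a spanning subgraph with $e=\ell+1$. Markov's inequality, applied with $e=\ell$ and with $e=\ell+1$, gives both claims.
\end{proof}

\section{Proof of Theorem~\ref{th-main}}\label{sec-proof1}

Assume $s^2>p_c$. Let $F[t]$ be the subgraph of $H$ induced by $(t_-,t]$, and let $B$ be the set of vertices within distance $L/2$ of $A$ in $F[n_0]$. The proof rests on three properties of $(G,G_1,G_2)$.
\begin{itemize}
\item[($\fa$)] The conclusions of Lemma~\ref{lem-anchor} hold.
\item[($\fb$)] The conclusions of Lemma~\ref{lem-sparse} hold.
\item[($\fc$)] $|B|\ge\beta n$, where $\beta=\zeta_1/20$.
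\end{itemize}
We already know that $\fa$ and $\fb$ hold whp. We first show that they control the running time and the false pairs. We then prove $\fc$ and use it to find the true pairs.

\medskip\noindent\textbf{Running time.}
For Step 1, list all $k$-element subsets of the signatures of light vertices, skipping signatures with more than $\log^6n$ elements, and sort the list. Each vertex contributes at most $(\log n)^{6k}=n^{o(1)}$ subsets. Under $\fa$, each subset is shared by at most one pair $(u,v)$, and there are at most $n$ anchor pairs.

A spider in Step 2 can be traversed from one of its feet by a walk of length at most $6L$ through light vertices. So each anchor pair gives at most $D^{O(L)}=n^{o(1)}$ pairs of spiders to check. The total time is $n^{1+o(1)}$.

\medskip\noindent\textbf{False pairs.}
Assume $\fa$ and $\fb$, and let $(u,v)\in M_r$ with $u\ne v$. The two spiders have the same feet $a_1,\dots,a_r$, so their union $U$ is a connected subgraph of $G^*$.

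Suppose $r=2$. The spiders are paths from $a_1$ to $a_2$. They are different, since they have $u$ and $v$ in the same position. So $U$ contains a cycle of length at most $4L$, and $u$ and $v$ lie within distance $4L$ of it. By $\fb$, only $n^{o(1)}D^{O(L)}=n^{o(1)}$ vertices are this close to such a cycle in $G^*$. Hence $M_2$ contains $n^{o(1)}$ false pairs.

Suppose $r=3$. By $\fb$, the graph $U$ has at most one cycle. So one of the three legs at $u$, say the leg to $a_1$, begins with a bridge of $U$ whose far side $U'$ is a tree. We have $a_1\in U'$ and $a_2,a_3\notin U'$. If $v\in U'$, the legs from $v$ to $a_2$ and $a_3$ both pass through $u$, although they must be disjoint apart from $v$. If $v\notin U'$, the leg from $v$ to $a_1$ passes through $u$ and then follows the unique path from $u$ to $a_1$. It is then longer than the leg from $u$ to $a_1$. Both cases are impossible, so $M_3$ contains no false pair.

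\medskip\noindent\textbf{Two tools.}
Fact~\ref{fact-local} has the following standard consequences for each fixed $R$.
\begin{itemize}
\item[(L1)] The fraction of vertices whose $R$-ball in $H$ has a given property converges in probability to the probability that the $R$-ball of the root of $\T$ has it.
\item[(L2)] If $\lambda\to\infty$, then whp all but $o(n)$ vertices have an $R$-ball in $G$ that is a tree with at most $\lambda$ vertices. Consequently, only $o(n)$ vertices are within distance $R$ of any set of $o(n)$ vertices.
\end{itemize}
The last assertion follows by using radius $2R$ and a slowly growing $\lambda$. For (L1), condition on $G$ and apply Chebyshev's inequality, noting that two random vertices have disjoint $R$-balls whp.

From now on we generate $G$ in a second way. Each slot $(t,j)$ with $t\ge3$ independently \emph{selects} either a vertex or an earlier slot. It selects each vertex $u<t$ with probability $(m+\delta)/c_{t,j}$, and then $u$ is its target. It selects each earlier slot owned by a vertex other than $2$ with probability $1/c_{t,j}$, and then it copies the target of that slot. This reproduces (\ref{eq-model}). The \emph{variables of a vertex} are the selections of its slots, together with the decisions whether their edges enter $G_1$ and $G_2$.

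We say that $z$ \emph{joins $x$ to $y$} if $(z,1)$ selects the vertex $x$, the slot $(z,2)$ selects the vertex $y$, and both edges lie in $H$. This event depends only on the variables of $z$. Since $c_{z,j}\le\nu z$, for all $X,Y\subseteq[z-1]$ we have
\begin{equation}\label{eq-join}
P(z\text{ joins a vertex of $X$ to a vertex of }Y)\ge\kappa|X||Y|/z^2,\qquad\kappa=s^4\chi^2 .
\end{equation}

\medskip\noindent\textbf{Property $\fc$.}
The set $A$ has vanishing density, so local convergence alone does not show that it is close to many vertices. We prove this by doubling time repeatedly. For a graph $F$, let $N_K(F)$ be the set of vertices in components with at least $K$ vertices. Put $\xi_K=P(|\T|\ge K)$, so that $\xi_K\downarrow\zeta_1$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem-conc}
For fixed $K$, whp $|N_K(F[t])|=(\xi_K+o(1))t$ uniformly in $t_0\le t\le n$.
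\end{lemma}

\begin{lemma}[The anchors are close to many vertices]\label{lem-spread}
Property $\fc$ holds whp.
\end{lemma}

\begin{proof}
Let $\epsilon=\zeta_1/5$, and fix $K$ with $(\log4)/K\le\kappa\epsilon^2/8$. Let $t_0\le T\le n/2$, and condition on the variables of the first $T$ vertices.

Choose a maximal subset of $N_K(F[T])$ whose elements are at pairwise distances greater than $2K$ in $F[T]$. Assign each vertex of $N_K(F[T])$ to a nearest element of this subset. The resulting \emph{cells} have diameter at most $4K$ in $F[T]$. Each contains the $K$-ball of its chosen element, and so has at least $K$ vertices. There are therefore at most $T/K$ cells.

Let $X$ and $Y$ be unions of cells, each of size at least $\epsilon T$. By (\ref{eq-join}), the probability that no $z\in(T,2T]$ joins a vertex of $X$ to a vertex of $Y$ is at most $e^{-\kappa\epsilon^2T/4}$. There are at most $4^{T/K}$ choices of $(X,Y)$. So with probability at least $1-e^{-\kappa\epsilon^2T/8}$ all such pairs are joined, and then the following holds:
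\begin{quote}
$(*)$ For every $B'\subseteq N_K(F[T])$ with $|B'|\ge\epsilon T$, all but at most $\epsilon T$ vertices of $N_K(F[T])$ are within distance $8K+2$ of $B'$ in $F[2T]$.
\end{quote}
To see this, let $X$ be the union of the cells meeting $B'$, and let $Y$ be the union of the cells containing a vertex farther than $8K+2$ from $B'$. No vertex can join $X$ to $Y$, so $|Y|<\epsilon T$.

Let $T_i=2^it_0$, and let $i^*=O(\log q)$ be the last index with $T_{i^*}\le n/2$. Whp, for all $i\le i^*$, property $(*)$ holds at $T_i$ and $|N_K(F[T_i])|\ge4\epsilon T_i$. Put $B_0=A\cap N_K(F[T_0])$. By $\fa$ we have $|B_0|\ge\epsilon T_0$.

Let $B_{i+1}$ consist of the vertices of $N_K(F[T_i])$ within distance $8K+2$ of $B_i$ in $F[T_{i+1}]$. By induction and $(*)$, we have $B_{i+1}\subseteq N_K(F[T_{i+1}])$ and $|B_{i+1}|\ge3\epsilon T_i\ge\epsilon T_{i+1}$. Thus $|B_{i^*}|\ge\epsilon n/4=\beta n$. Every vertex of $B_{i^*}$ is within distance $(8K+2)i^*\le L/2$ of $A$ in $F[n_0]$.
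\end{proof}

\medskip\noindent\textbf{True pairs.}
Let $\mathcal E$ be the event that $\fc$ holds and $F[n_0]$ has maximum degree at most $D$. It holds whp, and it is determined by the variables of the first $n_0$ vertices. For each $y\in B$, fix a shortest path $P_y$ from $y$ to $A$ in $F[n_0]$. On $\mathcal E$, any given vertex lies on $P_y$ for at most $D^L=n^{o(1)}$ choices of $y$.

\begin{lemma}[Attaching legs]\label{lem-legs}
Fix $r\le3$, $R\ge1$ and $\eta>0$. Let $n_0\le t$ and $t+\eta n\le t'\le n$. Condition on the variables of the first $t$ vertices, and suppose that $\mathcal E$ holds. Let $v\in[t]$, and let $Q_1,\dots,Q_r\subseteq[t]$ have size $R$. For large $n$, with probability at least $(1-e^{-\kappa\beta\eta R/8})^r$, there are distinct $z_1,\dots,z_r\in(t,t']$ and vertices $y_1,\dots,y_r\in B$ such that:
\begin{itemize}
\item $z_i$ joins a vertex of $Q_i$ to $y_i$, for each $i$;
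\item the paths $P_{y_i}$ are disjoint from one another and from $\{v\}\cup Q_1\cup\dots\cup Q_r$.
\end{itemize}
\end{lemma}

\begin{proof}
Split $(t,t']$ into $r$ intervals of length at least $\eta n/4$, and look for $z_i$ in the $i$th interval. At that stage the path $P_{y_i}$ has to avoid $O(L)$ known vertices. This rules out $n^{o(1)}$ elements of $B$ and leaves at least $\beta n/2$. By (\ref{eq-join}), the conditional probability that the $i$th interval contains no suitable vertex is at most
\[
\big(1-\kappa R\beta/(2n)\big)^{\eta n/4}\le e^{-\kappa\beta\eta R/8}.\qedhere
\]
\end{proof}

Call $v$ \emph{$r$-tied} if it is the center of an $r$-spider in $F[n]$ with feet in $A$ and legs of length at most $L$. Such a spider lies in both $G_1$ and $G_2$. Under $\fa$ its vertices are light and its feet give anchor pairs, so $(v,v)\in M_r$.

Let $Y_{r,R}(F)$ be the set of centers of $r$-spiders in $F$ whose legs all have length $R$. By (L1), $|Y_{r,R}(H)|/n$ converges in probability to a constant $\zeta_{r,R}$. By K\"onig's lemma, $\zeta_{r,R}\downarrow\zeta_r$ as $R\to\infty$.

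We first show that $\zeta_3>0$. Apply Lemma~\ref{lem-legs} with
\[
r=3,\quad R=1,\quad Q_1=Q_2=Q_3=\{v\},\quad t=n_0,\quad t'=\lfloor3n/4\rfloor,\quad\eta=1/5 .
\]
Let $Z$ be the set of $v\in(t_-,n_0]$ for which its conclusion holds. Every vertex of $Z$ is $3$-tied. Given the variables of the first $n_0$ vertices, on $\mathcal E$, the mean of $|Z|$ is at least $cn$. Changing the variables of one later vertex changes $|Z|$ by at most $1$. By the bounded differences inequality,
\begin{equation}\label{eq-Z}
|Z|\ge c_1n\quad\text{whp}
\end{equation}
for some constant $c_1>0$. Since $|A|=o(n)$, property (L2) shows that all but $o(n)$ vertices of $Z$ are farther than $R$ from $A$, and so lie in $Y_{3,R}(H)$. Hence $\zeta_{3,R}\ge c_1$ for every fixed $R$, and $\zeta_3\ge c_1$.

Next fix $r\in\{2,3\}$, $\eta\in(0,1/4)$ and $R$, and put $t=\lfloor(1-\eta)n\rfloor$. The graph $H[t]$ is our model on $t$ vertices, and $Y_{r,R}(H[t])\subseteq Y_{r,R}(H)$. By (L1), these two sets differ whp by at most $\eta n+o(n)$ vertices. By (L2), deleting $[t_-]$ removes only $o(n)$ further centers. So whp
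\[
|Y_{r,R}(H)\setminus Y_{r,R}(F[t])|\le\eta n+o(n).
\]

For $v\in Y_{r,R}(F[t])$, choose a spider that witnesses this, and let $Q_i$ be its $i$th leg with $v$ removed. Apply Lemma~\ref{lem-legs} with $t'=n$. When its conclusion holds, follow the $i$th leg to the vertex joined by $z_i$, and continue through $z_i$ and along $P_{y_i}$. These $r$ paths meet only at $v$ and have length at most $R+2+L/2\le L$. So $v$ is $r$-tied.

It follows that, on $\mathcal E$, the expected number of vertices of $Y_{r,R}(F[t])$ that are not $r$-tied is at most $3e^{-\kappa\beta\eta R/8}n$. Given $\epsilon,\epsilon'>0$, choose $\eta<\epsilon/2$ and then $R$ large. By Markov's inequality, with probability at least $1-\epsilon'-o(1)$, all but $\epsilon n$ vertices of $Y_{r,R}(H)$ are $r$-tied. Since $\zeta_{r,R}\ge\zeta_r$, the set $M_r$ contains whp at least $(\zeta_r-o(1))n$ true pairs.

Finally, a vertex of the $2$-core of $H$ whose $R$-ball is a tree lies in $Y_{2,R}(H)$. By (L2) this covers all but $o(n)$ vertices of the $2$-core. This completes the proof of Theorem~\ref{th-main}.

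\section{Proof of Theorem~\ref{th-opt}}\label{sec-proof2}

We begin with part (i), for which $\pi$ is again uniformly random. The plan is to exchange small components of $H$ in a way that changes neither the observation nor the probability of the outcome. The exchange has to respect both the order of arrival and the degrees.

A \emph{configuration} $\omega$ records the target of every slot and its \emph{status}, that is, which of $G_1$ and $G_2$ contain its edge. Let $d(u)$ be the number of slots $(t,j)$ with $t\ge3$ and target $u$. By (\ref{eq-model}), the probability of any assignment of targets, each older than the owner of its slot, is
\begin{equation}\label{eq-prob}
\prod_{u\in[n]}\ \prod_{i=0}^{d(u)-1}(m+\delta+i)\ \Big/\ \prod_{t=3}^n\prod_{j=1}^mc_{t,j}.
\end{equation}
Thus $P(\omega)$ depends only on the numbers $d(u)$ and the statuses.

Fix integers $K$ and $J$, and split $[n]$ into $J$ intervals of almost equal length, called \emph{blocks}. Call a slot, and its edge, \emph{blue} if the edge lies in $G_2$ but not in $G_1$. A component of $H$ is \emph{movable} if:
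\begin{itemize}
\item it has fewer than $K$ vertices and contains neither $1$ nor $2$;
\item each of its vertices is the target of at most $J$ blue slots;
\item no blue edge incident to it has both ends in one block.
\end{itemize}
List the vertices of a movable component in increasing order. Its \emph{type} consists of the multigraph that $H$ induces on the positions of this list, together with three data for each vertex $x$ of the list: the block of $x$, the set of $j$ for which $(x,j)$ is blue, and the number of blue slots with target $x$. The number of types is bounded in terms of $K$, $J$ and $m$.

Let $\Sigma(\omega)$ be the group of permutations of $[n]$ that map each movable component increasingly onto a movable component of the same type and fix all other vertices. For $\sigma\in\Sigma(\omega)$, define $\sigma\omega$ as follows. All statuses are unchanged, and so are the targets of slots that are not blue. If the blue slot $(t,j)$ has target $u$ in $\omega$, then the blue slot $(\sigma t,j)$ has target $\sigma u$ in $\sigma\omega$.

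\begin{lemma}[Exchanging components]\label{lem-switch}
The configuration $\sigma\omega$ is valid, and
\[
P(\sigma\omega)=P(\omega),\qquad G_1(\sigma\omega)=G_1(\omega),\qquad G_2(\sigma\omega)=\sigma(G_2(\omega)),\qquad\Sigma(\sigma\omega)=\Sigma(\omega).
\]
\end{lemma}

\begin{proof}
By the definition of type, the map $(t,j)\mapsto(\sigma t,j)$ permutes the blue slots. Consider a blue edge with ends $u<t$. If $\sigma$ moves either end, then the ends lie in different blocks. Since $\sigma$ preserves blocks, $\sigma u<\sigma t$. So $\sigma\omega$ is valid.

The vertices $x$ and $\sigma x$ are targets of equally many blue slots in $\omega$. Hence every $d(x)$ is unchanged, and (\ref{eq-prob}) gives $P(\sigma\omega)=P(\omega)$.

The graphs $G_1$ and $H$ have no blue edges, so they are unchanged. The graph $G_2$ consists of $H$ and the blue edges, and $\sigma$ is an automorphism of $H$. This gives $G_2(\sigma\omega)=\sigma(G_2(\omega))$.

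Finally, the set of vertices incident to a blue edge within a block is fixed pointwise by $\sigma$, so it is the same in $\omega$ and $\sigma\omega$. The other data that define movability and type are also unchanged. Hence $\Sigma(\sigma\omega)=\Sigma(\omega)$.
\end{proof}

The maps $(\omega,\pi)\mapsto(\sigma\omega,\pi\sigma^{-1})$ therefore partition the sample space into orbits. On each orbit, both the probability of an outcome and the observation $(G_1,\pi(G_2))$ are constant. Condition on the orbit, say that of $(\omega_0,\pi_0)$, and on any randomness used by the estimator. The lists are then fixed, while $\pi=\pi_0\sigma^{-1}$ with $\sigma$ uniform in $\Sigma(\omega_0)$.

Let $\mathcal C$ be the set of vertices occupying a given position in the movable components of a given type. For $u\in\mathcal C$, the vertex $\pi(u)$ is uniform on $\pi_0(\mathcal C)$. The expected number of successes in $\mathcal C$ is thus at most $|\mathcal C|\cdot\lambda/|\mathcal C|=\lambda$. The number of sets $\mathcal C$ is bounded, so the expected number of successes in movable components is $O(\lambda)=o(n)$.

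It remains to count the other vertices. By (L1), whp $|N_K(H)|=(\xi_K+o(1))n$. At most $mn/J$ vertices are targets of more than $J$ slots.

To count edges within blocks, note that each slot $(t,j)$ with $t>u$ and $t\ge3$ multiplies the expectation of $\deg(u)+\delta$ by $1+1/c_{t,j}$. Therefore
\begin{equation}\label{eq-meandeg}
\E\deg_{G[t]}(u)\le C(t/u)^\theta\qquad(u\le t).
\end{equation}
By (\ref{eq-model}), a given slot has target $u$ with probability at most $C/u$. So the $i$th block spans $O(n/(iJ))$ edges in expectation; for $i=1$ this holds because each vertex owns at most $m$ slots. Summing over $i$, the expected number of vertices in components that have fewer than $K$ vertices but are not movable is $O(Kn(\log J)/J)$.

Given $\epsilon,\epsilon'>0$, choose $K$ with $\xi_K<\zeta_1+\epsilon/2$, and then take $J$ large. By Markov's inequality, the number of successes exceeds $(\zeta_1+\epsilon)n$ with probability at most $\epsilon'+o(1)$. This proves (i).

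\medskip
We turn to part (ii), and take $\pi$ to be the identity once more. We may assume that $s^2>p_c$ and $\lambda\le\log n$. For $\rho\ge1$, let $\Li_\rho(u)$ be the union of the $\rho$-balls in $G_2$ around all $y$ such that $(x,y)\in M_3$ for some $x$ in the $\rho$-ball of $u$ in $G_1$. Take the largest $\rho\le\lambda$ for which both $\Li_\rho(u)$ and the $\rho$-ball of $u$ in $G_1$ have at most $\lambda$ vertices, and output $\Li(u)=\Li_\rho(u)$. If there is no such $\rho$, output the empty list. Given $M_3$, truncated breadth-first searches compute all lists in time $n^{1+o(1)}$.

Fix $\eta\in(0,1/4)$ and $R$, and let $t=\lfloor(1-\eta)n\rfloor$. Whp $M_3$ has no false pair, and then $\Li_{R+1}(u)$ lies in the $(2R+2)$-ball of $u$ in $G$. By (L2), we have $\Li(u)\supseteq\Li_{R+1}(u)$ for all but $o(n)$ vertices $u$. Recall that $(x,x)\in M_3$ for all $x\in Z$, whp. So the estimator succeeds at all but $o(n)$ of the vertices within distance $R+1$ of $Z$ in $H$.

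The set $Z$ is determined by the variables of the first $t$ vertices. Condition on these, and assume (\ref{eq-Z}). Each $u\in N_R(H[t])$ lies in a connected set of $R$ vertices of $H[t]$. By (\ref{eq-join}), with probability at least $1-e^{-\kappa c_1\eta R}$, some $z\in(t,n]$ joins a vertex of this set to a vertex of $Z$. In that case $u$ is within distance $R+1$ of $Z$ in $H$.

By (L1), whp $|N_R(H[t])|\ge(\zeta_1-\eta-o(1))n$. Taking $\eta$ small and then $R$ large, and applying Markov's inequality as before, we obtain (ii). This completes the proof of Theorem~\ref{th-opt}.

\section{Conclusion and Further Work}

We have shown that two subsampled copies of a preferential attachment graph can be partially matched exactly when $s^2>p_c$. Above this threshold the matching needs no seeds and takes almost linear time.

For estimators that make a single guess per vertex, our results place the optimal fraction of correct guesses between $\zeta_2$ and $\zeta_1$, but they do not determine it. The difference comes from the trees hanging off the $2$-core of $H$. It would also be interesting to know whether, for $s<1$, the fraction $\zeta_3$ is optimal among estimators that whp make no error.

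Step 1 relies on the heavy tail of the degrees, and it does not apply to uniform attachment. We expect similar signatures to remove the seeds in the Chung--Lu setting of \cite{yxl}, although we have not proved this.

\section*{Appendix: Concentration of the Large Components}

\begin{proof}[Proof of Lemma~\ref{lem-conc}]
Adding or deleting one edge changes $|N_K|$ by at most $2K$. By (L1), we have $\E|N_K(H[t])|=(\xi_K+o(1))t$ as $t\to\infty$. By (\ref{eq-meandeg}), the expected number of edges of $G[t]$ that meet $[t_-]$ is at most
\[
Ct^\theta t_-^{\chi}\le Ct(\log n)^{-\chi}\qquad(t\ge t_0).
\]
Hence $\E|N_K(F[t])|=(\xi_K+o(1))t$ uniformly in $t_0\le t\le n$.

For concentration, use the second construction of $G$ from Section~\ref{sec-proof1}, and reveal the variables one slot at a time. Changing the variables of a slot owned by $u$ affects only its own edge and the edges of the slots that copy it, directly or through a chain of copies. This set of slots is determined by later selections alone.

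If the set has $N$ elements just before slot $(z,j)$ is filled, it gains that slot with probability at most $N/c_{z,j}$. Its expected size at time $t$ is therefore at most
\[
\prod_{z=\max(u,3)}^{t}\ \prod_{j=1}^m\Big(1+\frac1{c_{z,j}}\Big)\le C(t/u)^\theta .
\]
Replacing one edge by another changes $|N_K|$ by at most $4K$. So the corresponding increment of the Doob martingale of $|N_K(F[t])|$ is at most $CK(t/u)^\theta$ in absolute value.

Since $\theta<1$, the squares of these bounds sum to $O(t^{2-c})$. By Azuma's inequality, $|N_K(F[t])|$ differs from its mean by more than $t/\log t$ with probability at most $2\exp(-ct^{c}/\log^2t)$. As $t_0=n^{1-o(1)}$, a union bound over $t$ completes the proof.
\end{proof}

\end{document}
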